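\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\duality}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\begin{document}
\title[Embeddings into normed spaces of sublinear dimension]{Low distortion embeddings into normed spaces of sublinear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every metric space with $n$ points embeds with distortion $2+\varepsilon$ into a normed space of dimension $O(\varepsilon^{-1}\sqrt n\log^3n)$. Together with known lower bounds, this shows that $2$ is the threshold distortion for sublinear dimension, and that the dimension required by any fixed distortion strictly between $2$ and $3$ is $n^{1/2+o(1)}$. We also lower, from $2k-1$ to any number greater than $2k-2$, the distortion at which dimension $n^{1/k+o(1)}$ is known to suffice.
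\end{abstract}
\maketitle

\section{Introduction}
Let $N(n,D)$ be the least integer $N$ such that every metric space with $n$ points embeds with distortion at most $D$ into some normed space of dimension at most $N$. The norm may depend on the metric. Fr\'echet's embedding gives $N(n,D)\leq n-1$, and the problem of finding the true order of $N(n,D)$ goes back to Johnson and Lindenstrauss~\cite{JL}. After the first lower bound of Bourgain~\cite{Bourgain} and the first sublinear upper bound of Johnson, Lindenstrauss and Schechtman~\cite{JLS}, Arias-de-Reyna and Rodr\'\i guez-Piazza~\cite{AR} proved that $N(n,D)$ is proportional to $n$ when $D<2$. Matou\v sek~\cite{Matousek} extended their method to larger $D$ by means of graphs of large girth, which gives $N(n,D)\geq c\sqrt n$ for $D<3$. He also proved that, for every integer $k\geq2$,
\begin{equation}\label{e:Mat}
 N(n,D)\leq Ck\,n^{1/k}\log n\qquad\text{if } D\geq 2k-1.
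\end{equation}
See~\cite{Naor} for a survey, and~\cite{AT} for the solution when $D$ is at least of order $\log n$. For fixed $D$ we know of no improvement on the exponent in~\eqref{e:Mat}. These results leave open a basic question: how much distortion is needed to make the dimension $o(n)$? They place the threshold somewhere in $[2,3]$, and for $2\leq D<3$ they allow any order of growth between $\sqrt n$ and $n$.

In this note we show that the threshold is $2$ and that the lower bound has the right exponent:
\[
 c\sqrt n\leq N(n,D)\leq \frac{C}{D-2}\,\sqrt n\,\log^3 n\qquad\text{for } 2<D<3.
\]
More generally, $N(n,D)\leq n^{1/k+o(1)}$ for every fixed $D>2k-2$, which improves the exponent in~\eqref{e:Mat} on each interval $(2k-2,2k-1)$. It is essential that the norm depends on the metric: a single normed space which receives all $n$-point spaces with a fixed distortion $D<3$ has dimension at least proportional to $n$~\cite{Matousek}.

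The threshold $2$ also appears in the argument of Proch\'azka and S\'anchez-Gonz\'alez~\cite{PSG}, who exhibit a countable graph that embeds with distortion less than $2$ only into spaces containing $\ell_1$. They observe that a functional norming the difference of the images of two vertices at distance $4$ must separate all neighbours of one vertex from all neighbours of the other. In general, for a $1$-Lipschitz function $\varphi$ and $r=d(x,y)/(2D)$,
\begin{equation}\label{e:key}
 \varphi(x)-\varphi(y)\geq \frac{d(x,y)}{D}\quad\Longrightarrow\quad
 \varphi(a)>\varphi(b)\ \text{ whenever } d(a,x)<r,\ d(b,y)<r.
\end{equation}
The lower bounds of \cite{AR,Matousek} can be derived from the same inequality, as we recall in the Appendix. To obtain an upper bound we show that near $D=2$ the two balls in~\eqref{e:key} are all that matters. If one of them has many points, it meets a small set chosen in advance, and the distance to a point of that set serves as $\varphi$. If both have few points, a function supported by the two balls serves as $\varphi$. The main step is to approximate all these sparse functions, in the Lipschitz norm, from one subspace of small dimension, with no dependence on the ratio of the largest to the smallest distance.

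Several of our tools are borrowed. Random sets that hit large balls are used in \cite{Bourgain,Matousek,TZ}. Replacing a sparse vector by a nearby vector from a random subspace is familiar from compressed sensing~\cite{CT}. Lipschitz partitions of unity at all scales are used in the extension theory of Lipschitz maps~\cite{LN}, and collapsing short distances to limit the number of relevant scales is a standard device in the theory of embeddings.

Our method does not reach the endpoint $D=2$, and it does not determine the exponent for any $D\geq3$.
\begin{prob}
Is $N(n,2)=o(n)$? Is $N(n,D)=n^{1/3+o(1)}$ for $3\leq D<4$?
\end{prob}

We finish with some notation. All spaces are real, $n\geq 3$, and logarithms are natural. The letters $c,C$ stand for positive absolute constants that may change from line to line. We write $t_+=\max\set{t,0}$, we denote by $\Lip(\varphi)$ the Lipschitz constant of $\varphi$, and $B(x,r)=\set{w:d(x,w)<r}$ is the \emph{open} ball. A map $f$ from $(M,d)$ to a normed space has distortion at most $D$ if, after rescaling, $d(x,y)\leq\norm{f(x)-f(y)}\leq Dd(x,y)$ for all $x,y$.

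A linear space $E$ of real functions on a finite metric space $M$ will be called \emph{$D$-norming} if for all $x\neq y$ there is $\varphi\in E$ with $\Lip(\varphi)\leq1$ and $\abs{\varphi(x)-\varphi(y)}\geq d(x,y)/D$. In this case $M$ embeds with distortion at most $D$ into a normed space of dimension at most $\dim E$. Indeed, fix $x_0\in M$, equip $E_0=\set{\varphi-\varphi(x_0):\varphi\in E}$ with the norm $\Lip$, and send each point of $M$ to the corresponding evaluation functional in $E_0^*$.

\section{Results}
Throughout this section $(M,d)$ is a metric space with $n$ points. For $\delta>0$ put
\[
 d_\delta(x,y)=\min\Big\{\sum_{i=1}^l\big(d(x_{i-1},x_i)-\delta\big)_+ : x=x_0,x_1,\dots,x_l=y\Big\}.
\]
This is a pseudometric on $M$. It suffices to consider chains without repetitions, so
\begin{equation}\label{e:collapse}
 d-n\delta\leq d_\delta\leq d,\qquad\text{and}\qquad d_\delta(x,y)=0\ \text{ if } d(x,y)\leq\delta.
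\end{equation}
We first construct the square root of a partition of unity at each dyadic scale.

\begin{lem}\label{l:partition}
For every $j\in\mathbb Z$ there is a map $u_j:M\to\ell_2(M)$, whose values are unit vectors with nonnegative coordinates, such that for all $w,w',z\in M$
\begin{enumerate}
\item[(a)] $u_j(w)(z)=0$ if $d(w,z)\geq2^{j+1}$;
\item[(b)] $u_j(w)=u_j(w')$ if $d(w,w')\leq 2^j/n$;
\item[(c)] $\norm{u_j(w)-u_j(w')}\leq C\,2^{-j}d(w,w')\log n$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\delta=2^j/n$ and $m=\lceil\log n\rceil+1$. Put
\[
 b_w(z)=\big(1-2^{-j}d_\delta(w,z)\big)_+,\qquad a_w(z)=b_w(z)^m,\qquad u_j(w)=\frac{a_w}{\norm{a_w}}.
\]
Note that $\norm{a_w}\geq a_w(w)=1$. Properties (a) and (b) follow from~\eqref{e:collapse}.

For $0\leq t\leq1$ we have $t^{m-1}\leq et^m+1/n$, as one sees by treating $t\geq1/e$ and $t<1/e$ separately. Hence $\norm{b_w^{m-1}}\leq e\norm{a_w}+n^{-1/2}\leq4\norm{a_w}$. By the mean value theorem,
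\[
 \abs{a_w(z)-a_{w'}(z)}\leq m2^{-j}d(w,w')\big(b_w(z)^{m-1}+b_{w'}(z)^{m-1}\big),
\]
and therefore
\[
 \norm{a_w-a_{w'}}\leq 8m2^{-j}d(w,w')\max\set{\norm{a_w},\norm{a_{w'}}}.
\]
Any two nonzero vectors satisfy $\big\Vert a/\norm a-a'/\norm{a'}\big\Vert\leq2\norm{a-a'}/\max\set{\norm a,\norm{a'}}$. This gives (c).
\end{proof}

The next lemma is the heart of the proof. It provides one Lipschitz map into a Hilbert space such that every ball carries a bump function which is a linear functional of this map. The norm of the functional is controlled by the number of points in the ball.

\begin{lem}\label{l:Hilbert}
There are a Hilbert space $H$ and a map $F:M\to H$ with $\Lip(F)\leq C\log^{3/2}n$ and with the following property. If $x\in M$, $0<r\leq\diam M$ and $1/n\leq\eta\leq1/2$, then there is $\xi\in H$ with
\[
 \norm{\xi}^2\leq C\abs{B(x,r)}\log n
\]
such that the function $h=\duality{\xi,F(\cdot)}$ satisfies
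\begin{equation}\label{e:bump}
 \Lip(h)\leq1,\qquad 0\leq h\leq\big(r-d(x,\cdot)\big)_+,\qquad h(x)\geq(1-\eta)r.
\end{equation}
\end{lem}
\begin{proof}
Let $J=\set{j\in\mathbb Z:2^j\leq\diam M}$. For $j\in J$, $w\in M$ and $p=(z,z')\in M\times M$ put
\[
 v_j(w)(p)=u_j(w)(z)\,u_{j+1}(w)(z'),\qquad
 \mu_j(p)=\Big(\sum_{w\in M}v_j(w)(p)^2\Big)^{1/2},
\]
and
\[
 F_j(w)(p)=2^j\,\frac{v_j(w)(p)^2}{\mu_j(p)},
\]
where $0/0=0$. The vector $v_j(w)=u_j(w)\otimes u_{j+1}(w)$ has norm one in $\ell_2(M\times M)$, and $0\leq v_j(w)(p)\leq\mu_j(p)$. Thus $\norm{F_j(w)}\leq2^j$, and $F(w)=(F_j(w))_{j\in J}$ belongs to the Hilbert space $H=\ell_2(J\times M\times M)$.

Let us estimate $\Lip(F)$. Fix $w\neq w'$ and write $t=d(w,w')$. Factoring the difference of squares in each coordinate, we get
\[
\begin{split}
 \norm{F_j(w)-F_j(w')}&\leq2^{j+1}\norm{v_j(w)-v_j(w')}\\
 &\leq 2^{j+1}\big(\norm{u_j(w)-u_j(w')}+\norm{u_{j+1}(w)-u_{j+1}(w')}\big).
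\end{split}
\]
The left side is at most $2^{j+2}$. By Lemma~\ref{l:partition} it is also at most $Ct\log n$, and it vanishes when $2^j\geq nt$. We use the first bound for $2^j\leq t$, and the second for the at most $1+\log_2n$ indices with $t<2^j<nt$. This gives $\norm{F(w)-F(w')}^2\leq Ct^2\log^3n$.

Now fix $x$, $r$ and $\eta$. Put $\delta=\eta r/(2n)$ and
\[
 g(w)=\big((1-\eta/2)r-d_\delta(x,w)\big)_+.
\]
By~\eqref{e:collapse}, the function $g$ is $1$-Lipschitz, $0\leq g\leq(r-d(x,\cdot))_+$, and $g(w)=g(w')$ whenever $d(w,w')\leq\delta$. For $j\in\mathbb Z$ define
\[
 g_j=(g-2^{j+1})_+,\qquad h_j(w)=\sum_{z\in M}u_j(w)(z)^2g_j(z).
\]
Let $j_0$ be the largest integer with $2^{j_0+1}\leq\delta$, and let $j_1$ be the least integer with $2^{j_1+1}\geq r$. Then $j_0<j_1$, $j_1\in J$ and $2^{j_1-j_0}\leq4r/\delta\leq8n^2$.

Since $g\leq r$, we have $h_{j_1}=0$. If $u_{j_0}(w)(z)\neq0$, then $d(w,z)<\delta$ by Lemma~\ref{l:partition}(a), so $g(z)=g(w)$. Hence $h_{j_0}=g_{j_0}$. We take $h=g_{j_0}$. It satisfies~\eqref{e:bump}, because $h(x)\geq(1-\eta/2)r-\delta\geq(1-\eta)r$.

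It remains to find $\xi$. For $j_0\leq j<j_1$ put
\[
 \xi_j(z,z')=2^{-j}\mu_j(z,z')\big(g_j(z)-g_{j+1}(z')\big),
\]
and put $\xi_j=0$ for the other $j\in J$. As $u_j(w)$ and $u_{j+1}(w)$ are unit vectors, for $j_0\leq j<j_1$ we have
\[
 \duality{\xi_j,F_j(w)}=\sum_{z,z'}v_j(w)(z,z')^2\big(g_j(z)-g_{j+1}(z')\big)=h_j(w)-h_{j+1}(w).
\]
Summing over $j$ shows that $\xi=(\xi_j)_{j\in J}$ satisfies $\duality{\xi,F(w)}=h(w)$. By the definition of $\mu_j$,
\begin{equation}\label{e:energy}
 \norm{\xi_j}^2=4^{-j}\sum_{w\in M}\ \sum_{z,z'}v_j(w)(z,z')^2\big(g_j(z)-g_{j+1}(z')\big)^2 .
\end{equation}
Suppose that $v_j(w)(z,z')\neq0$. Then $d(w,z)<2^{j+1}$ and $d(w,z')<2^{j+2}$, so
\[
 \abs{g_j(z)-g_{j+1}(z')}\leq d(z,z')+2^{j+1}\leq2^{j+3}.
\]
If in addition $w\notin B(x,r)$, then $g(w)=0$. In that case $g(z)<2^{j+1}$ and $g(z')<2^{j+2}$, that is, $g_j(z)=g_{j+1}(z')=0$. So only the points $w\in B(x,r)$ contribute to~\eqref{e:energy}, and each of them contributes at most $64$. Therefore
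\[
 \norm\xi^2\leq64(j_1-j_0)\abs{B(x,r)}\leq C\abs{B(x,r)}\log n.\qedhere
\]
\end{proof}

To reduce the dimension of $H$ we use the Johnson--Lindenstrauss lemma \cite{JL}, \cite[Section~15.2]{MatousekBook}. The following form is obtained by applying it to the sums and differences of the normalized vectors.

\begin{thm}\label{t:JL}
Let $V$ be a set of at most $K$ vectors in a Hilbert space $H$, where $K\geq2$, and let $0<\theta<1$. There are $N\leq C\theta^{-2}\log K$ and a linear map $T:H\to\ell_2^N$ such that
\[
 \abs{\duality{Ta,Tb}-\duality{a,b}}\leq\theta\norm a\norm b\qquad\text{for all }a,b\in V.
\]
\end{thm}

\begin{cor}\label{c:sparse}
Let $s\geq1$, $0<\eta\leq1/2$ and $0<\lambda\leq1/2$. There is a linear space $E$ of functions on $M$, with
\[
 \dim E\leq Cs\eta^{-2}\log^5n,
\]
which has the following property. If $x\neq y$ and the balls of radius $r=\lambda d(x,y)$ around $x$ and $y$ have at most $s$ points each, then some $\varphi\in E$ satisfies
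\[
 \Lip(\varphi)\leq1+2\eta,\qquad \varphi(x)-\varphi(y)\geq2(1-\eta)r-2\eta\,d(x,y).
\]
\end{cor}
\begin{proof}
Let $\mathcal B$ be the set of pairs $(x,r)$ such that $\abs{B(x,r)}\leq s$ and $r=\lambda d(x,y)$ for some $y\neq x$. It has at most $n^2$ elements. We first find $E$ and, for each $(x,r)\in\mathcal B$, functions $h_{x,r}$ satisfying~\eqref{e:bump} and $\tilde h_{x,r}\in E$ such that
\begin{equation}\label{e:approx}
 \Lip(\tilde h_{x,r}-h_{x,r})\leq\eta.
\end{equation}
If $\eta<1/n$, we take for $E$ the space of all functions and put $\tilde h_{x,r}=h_{x,r}=(r-d(x,\cdot))_+$. Otherwise let $F$ and $h_{x,r}=\duality{\xi_{x,r},F(\cdot)}$ be given by Lemma~\ref{l:Hilbert}. There is an absolute constant $C_1\geq1$ with $\norm{\xi_{x,r}}\Lip(F)\leq C_1\sqrt s\log^2n$. Apply Theorem~\ref{t:JL}, with $\theta=\eta/(C_1\sqrt s\log^2n)$, to the at most $2n^2$ vectors $\xi_{x,r}$ and $F(w)-F(w')$. Let $E$ be the span of the coordinate functions of $T\circ F$. It has the required dimension, it contains $\tilde h_{x,r}=\duality{T\xi_{x,r},TF(\cdot)}$, and~\eqref{e:approx} holds by the choice of $\theta$.

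Now let $x,y,r$ be as in the statement, and put $\psi=h_{x,r}-h_{y,r}$. We claim that $\Lip(\psi)\leq1$. For $w,w'\in M$,
\[
 \psi(w)-\psi(w')=\big(h_{x,r}(w)-h_{x,r}(w')\big)+\big(h_{y,r}(w')-h_{y,r}(w)\big).
\]
If $h_{x,r}(w)=0$ or $h_{y,r}(w')=0$, one bracket is nonpositive and the other is at most $d(w,w')$. Otherwise, by~\eqref{e:bump} and $2r\leq d(x,y)$, the sum is at most
\[
 h_{x,r}(w)+h_{y,r}(w')\leq2r-d(x,w)-d(y,w')\leq d(w,w').
\]
This proves the claim. Moreover $h_{x,r}(y)=h_{y,r}(x)=0$, so $\psi(x)-\psi(y)\geq2(1-\eta)r$. The function $\varphi=\tilde h_{x,r}-\tilde h_{y,r}\in E$ satisfies $\Lip(\varphi-\psi)\leq2\eta$, and both estimates follow.
\end{proof}

\begin{thm}\label{t:Main}
For every $0<\varepsilon\leq1$, each metric space with $n$ points embeds with distortion at most $2+\varepsilon$ into a normed space of dimension at most $C\varepsilon^{-1}\sqrt n\log^3n$.
\end{thm}
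\begin{proof}
Put $s=\varepsilon\sqrt n/\log^2n$. If $s<1$, then $\varepsilon^{-1}\sqrt n\log^3n>n$ and Fr\'echet's embedding suffices. So let $s\geq1$.

Call a ball $B(x,d(x,y)/4)$, where $x\neq y$, \emph{large} if it has more than $s$ points. Choose $\lceil2(n/s)\log n\rceil$ points of $M$ independently and uniformly. A given large ball contains none of them with probability at most $n^{-2}$, and there are fewer than $n^2$ large balls. Hence there is a set $L\subset M$ with $\abs L\leq C(n/s)\log n$ that meets every large ball.

Let $E$ be the space from Corollary~\ref{c:sparse} for $\lambda=1/4$ and $\eta=\varepsilon/20$. Let $E'$ be spanned by $E$ and the functions $d(\cdot,z)$, $z\in L$. Then
\[
 \dim E'\leq Cs\varepsilon^{-2}\log^5n+C\,\frac ns\log n\leq C\varepsilon^{-1}\sqrt n\log^3n .
\]
We check that $E'$ is $(2+\varepsilon)$-norming. Let $x\neq y$ and $R=d(x,y)$. If $B(x,R/4)$ is large, it contains some $z\in L$, and
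\[
 d(y,z)-d(x,z)\geq R-2d(x,z)>R/2.
\]
The same argument applies if $B(y,R/4)$ is large. If neither ball is large, Corollary~\ref{c:sparse} gives $\varphi\in E$ with $\Lip(\varphi)\leq 1+2\eta$ and
\[
 \frac{\varphi(x)-\varphi(y)}{1+2\eta}\geq\frac{1-5\eta}{2(1+2\eta)}\,R\geq\frac R{2+\varepsilon}.
\]
The last inequality holds because $(2+\varepsilon)(1-\varepsilon/4)\geq2+\varepsilon/4\geq2(1+2\eta)$.
\end{proof}

\begin{cor}\label{c:threshold}
If $2<D<3$, then $c\sqrt n\leq N(n,D)\leq C(D-2)^{-1}\sqrt n\log^3n$. Moreover,
\[
 \inf\set{D\geq1: N(n,D)=o(n)}=2.
\]
\end{cor}
\begin{proof}
Combine Theorem~\ref{t:Main} with the known lower bounds in Proposition~\ref{p:lower} below.
\end{proof}

For larger distortions we use Corollary~\ref{c:sparse} in place of the first step of the ball growing argument behind~\eqref{e:Mat}. The remaining steps follow Matou\v sek~\cite{Matousek}.

\begin{thm}\label{t:general}
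Let $k\geq2$ be an integer and $0<\varepsilon\leq1$. Then
\[
 N\big(n,(2k-2)(1+\varepsilon)\big)\leq Ck^2\varepsilon^{-2}n^{1/k}\log^5n .
\]
\end{thm}
\begin{proof}
Put $s=n^{1/k}$ and $\eta=\varepsilon/(10k)$. Let $E$ be the space from Corollary~\ref{c:sparse} for $\lambda=1/(4k-4)$. For each integer $1\leq l\leq2\log_2n+2$ choose $\lceil32s\log n\rceil$ independent random subsets $Z$ of $M$, putting each point into $Z$ independently with probability $2^{-l}$. Let $E'$ be spanned by $E$ and the functions $d(\cdot,Z)$, where $Z$ runs through the nonempty chosen sets. This adds at most $Cs\log^2n$ to the dimension. It is thus enough to show that $E'$ is $(2k-2)(1+\varepsilon)$-norming with positive probability.

Fix $x\neq y$, put $\Delta=d(x,y)/(2k-2)$, and for $1\leq i\leq k$ let
\[
 t_i=\big(i-\tfrac12\big)\Delta,\qquad n_i=\max\set{\abs{B(x,t_i)},\abs{B(y,t_i)}}.
\]
Note that $t_1=\lambda d(x,y)$. If $n_1\leq s$, Corollary~\ref{c:sparse} gives $\varphi\in E$ with $\Lip(\varphi)\leq1+2\eta$ and
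\[
 \frac{\varphi(x)-\varphi(y)}{1+2\eta}\geq\frac{1-4k\eta}{1+2\eta}\,\Delta\geq\frac\Delta{1+\varepsilon},
\]
as required.

Suppose that $n_1>s$. Since $n_k\leq s^k$, there is $i\leq k-1$ with $n_{i+1}\leq sn_i$. By symmetry we may assume that $n_i=\abs{B(x,t_i)}$. The balls $B(x,t_i)$ and $B(y,t_{i+1})$ are disjoint, because $t_i+t_{i+1}=2i\Delta\leq d(x,y)$. Choose $l$ with $2sn_i\leq2^l<4sn_i$; it lies in the prescribed range. A random set $Z$ of density $2^{-l}$ misses $B(y,t_{i+1})$ with probability at least $1-2^{-l}sn_i\geq1/2$. Independently, it meets $B(x,t_i)$ with probability at least $1-\exp(-2^{-l}n_i)\geq1/(8s)$. When both events occur,
\[
 d(y,Z)-d(x,Z)\geq t_{i+1}-t_i=\Delta.
\]
The probability that this happens for none of the chosen sets of density $2^{-l}$ is at most $(1-1/(16s))^{32s\log n}\leq n^{-2}$. There are fewer than $n^2$ pairs $x,y$, so with positive probability $E'$ works for all of them.
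\end{proof}

\section{Appendix}
For completeness we derive from~\eqref{e:key} the lower bounds used in Corollary~\ref{c:threshold}. They are not new: the method is that of \cite{AR,Matousek}. It is a finite counterpart of the argument in~\cite{PSG}, with the following theorem of Warren~\cite{Warren} in the role of Rosenthal's $\ell_1$ theorem.

\begin{thm}\label{t:Warren}
If $K\geq v$, then $K$ real polynomials of degree at most $2$ in $v$ variables attain at most $(8eK/v)^v$ sign patterns in $\set{-1,1}^K$.
\end{thm}

\begin{prop}\label{p:lower}
We have $N(n,D)\geq cn$ if $D<2$, and $N(n,D)\geq c\sqrt n$ if $D<3$.
\end{prop}
\begin{proof}
Let $G$ be a $p$-regular bipartite graph with parts $P,Q$ of size $m$ and with no cycle shorter than $2l$. Let $D<l$ and $N=N(3m,D)$. We claim that
\begin{equation}\label{e:degree}
 p<8(2N+1).
\end{equation}
Assign a sign $\sigma(a,b)\in\set{-1,1}$ to each edge $ab$ of $G$, where $a\in P$ and $b\in Q$. Form a graph $G_\sigma$ on $(P\times\set{-1,1})\cup Q$ by joining $(a,\sigma(a,b))$ to $b$ for every edge $ab$. Equip it with the shortest path distance truncated at $2l$. The edges of $G_\sigma$ correspond bijectively to those of $G$. So a path from $(a,1)$ to $(a,-1)$ projects to a closed walk in $G$ without repeated edges, and such a walk contains a cycle. Hence $(a,1)$ and $(a,-1)$ are at distance $2l$.

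Take a norm on $\mathbb R^N$ and a map $f:G_\sigma\to\mathbb R^N$ with $d(x,y)\leq\norm{f(x)-f(y)}\leq Dd(x,y)$. For $a\in P$ let $x_a^*$ be a functional of norm one that norms $f(a,1)-f(a,-1)$. Let $t_a$ be the mean of its values at these two points. Then $x_a^*(f(a,1))\geq t_a+l$ and $x_a^*(f(a,-1))\leq t_a-l$. Along an edge of $G_\sigma$ the value of $x_a^*\circ f$ changes by at most $D<l$. Therefore
\[
 \sigma(a,b)\big(x_a^*(f(b))-t_a\big)>0\qquad\text{for every edge }ab\text{ of }G.
\]
The expressions in parentheses are $K=mp$ fixed polynomials of degree $2$ in the $v=m(2N+1)$ coordinates of the $x_a^*$, $t_a$ and $f(b)$. As $\sigma$ was arbitrary, they attain all $2^K$ sign patterns. If $u=K/v$ were at least $8$, Theorem~\ref{t:Warren} would give $2^u\leq8eu$, which is false for $u\geq8$. This proves~\eqref{e:degree}.

For $D<2$ apply~\eqref{e:degree} to the complete bipartite graph, where $l=2$ and $p=m$. For $D<3$ apply it to the incidence graph of a projective plane of prime order $q$, where $l=3$, $m=q^2+q+1$ and $p=q+1$. Since $N(n,D)$ is at least $1$ and is nondecreasing in $n$, Bertrand's postulate gives the estimate for all $n$.
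\end{proof}

We have not tried to optimize the power of $\log n$ in Theorem~\ref{t:Main}. Proposition~\ref{p:lower} leaves open whether any logarithmic factor is needed for a fixed $D\in(2,3)$.

\end{document}
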